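# Pay-as-bid auctions are 3/4 efficient, and their worst-case loss is linear in bidder size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the pay-as-bid (discriminatory) auction of $k$ identical units to bidders with independent submodular valuations. Since 2013 the best general welfare guarantee for its Bayes–Nash equilibria has been $1-1/e$, which the standard proof technique provably cannot improve. We show that every equilibrium achieves at least $3/4$ of the optimal welfare. We then determine how the loss depends on the size of the bidders. If each bidder values at most $d$ units, every equilibrium achieves at least a $1-15d/k$ fraction of the optimum, and the order $d/k$ is tight. These results need no symmetry, density, bounded-support or no-overbidding assumption, and they hold for every tie-breaking rule.

## 1. Introduction

The pay-as-bid and uniform-price auctions are the two standard ways to sell identical goods such as government bonds. Both are inefficient in general, and neither is better on every instance [1]. We ask how much welfare the pay-as-bid auction can lose, and how the loss depends on market power.

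### Previous results

**General bounds.** Improving on Syrgkanis and Tardos [2], de Keijzer, Markakis, Schäfer and Telelis [3] proved that every Bayes–Nash equilibrium with submodular bidders achieves $1-1/e\approx0.632$ of the optimal welfare. They also proved that their proof template, which includes smoothness, cannot do better. They left open whether the bound is tight.

To my knowledge, $1-1/e$ has remained the best general bound, even for mixed equilibria with complete information. Christodoulou, Kovács, Sgouritsa and Tang [4] reproved it, and showed that it is tight for *heterogeneous* items. Markakis, Sgouritsa and Tsikiridis [5] obtained better bounds in special cases with complete information and capped-additive valuations.

**One unit.** For $k=1$, Hoy, Taggart and Wang [6] proved the guarantee $0.743$. Jin and Lu [7] found the exact value $1-1/e^2\approx0.865$. With correlated values, $1-1/e$ is tight already for one unit [8].

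**Large markets.** Swinkels [9, 10] proved that pay-as-bid auctions become efficient in the large-market limit, under distributional assumptions. Hartline, Shah and vonAllmen [11] recently proved limit guarantees that also cover approximate equilibria. They assume unit demand, bounded values and a lower bound on the densities. I know of no earlier distribution-free rate of convergence, even for unit demand.

### New results

Let $\mathrm{SW}$ be the expected welfare of a Bayes–Nash equilibrium and $\mathrm{OPT}$ the expected optimal welfare. Valuations are submodular and independent across bidders.

**Theorem 1.** *Every equilibrium of the pay-as-bid auction satisfies $\mathrm{SW}\ge\frac34\,\mathrm{OPT}$.*

**Theorem 2.** *If every bidder has positive marginal value for at most $d$ of the $k$ units, then every equilibrium satisfies*
$$\mathrm{SW}\ge\Big(1-\frac{15d}{k}\Big)\mathrm{OPT}.$$

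**Theorem 3.** *Whenever $d$ divides $k$, some instance as in Theorem 2 has an equilibrium with $\mathrm{SW}\le\big(1-\frac{d}{36k}\big)\mathrm{OPT}$.*

Theorem 1 answers the question of [3]: the bound $1-1/e$ is not tight. The three theorems together show that, for every $s\in(0,1]$, the worst relative loss among auctions with $d/k\le s$ lies between $s/72$ and $\min(15s,1/4)$. For unit-demand bidders the worst-case efficiency is $1-\Theta(1/k)$.

The theorems also rank the two formats in the worst case, even when uniform-price bidders use only undominated strategies. Such uniform-price equilibria can have efficiency arbitrarily close to $1-1/e$ [12], which is below the guarantee of Theorem 1. They can also lose a quarter of the welfare when $d=2$ and $k\to\infty$ (Section 5), whereas pay-as-bid then loses $O(1/k)$.

I do not determine the exact constant for unrestricted demands. By Theorem 1 and [7], it lies in $[3/4,\,1-1/e^2]$.

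### Ideas

Theorem 1 combines two kinds of deviation. The upward ones are a weighted form of the randomized bids of [2, 3]. The downward ones use the fact that winners do not want to bid less, as in the single-unit analyses [6, 7]. Those analyses rely on the product formula for the distribution of the highest bid, which is unavailable with multi-unit demand. We replace it by an entropy inequality for the residual supply.

Theorem 2 starts from Swinkels's intuition that small bidders all face nearly the same problem. We compare every bid with the best response to one common price distribution. The total regret in this comparison can be charged to at most $2d$ marginal winning bids. A maximal inequality then converts regret into a welfare bound.

## 2. Model and a best-response lemma

There are $k$ units and $n\ge2$ bidders. Bidder $i$ has marginal values $m_{i1}\ge\dots\ge m_{ik}\ge0$. The vectors $m_i$ are independent and otherwise arbitrarily distributed, with $\mathrm{OPT}<\infty$.

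Bidder $i$ submits bids $b_{i1}\ge\dots\ge b_{ik}\ge0$. This is the standard bidding interface of [3]. Call a pair $j=(i,x)$ a *slot*. The $k$ slots with the highest bids win, and each winner pays its bid. Ties are broken by any rule that depends on the bids and on independent randomness, with each bidder's winning slots forming a prefix. Let $W$ be the set of winning slots.

Fix a possibly mixed Bayes–Nash equilibrium. The pairs $(m_i,b_i)$ are then independent, and almost surely $b_i$ maximizes bidder $i$'s expected value minus payment. We have $\mathrm{SW}=\mathrm{Util}+\mathrm{Rev}$, where
$$\mathrm{Util}=\mathbb E\sum_{j\in W}(m_j-b_j),\qquad \mathrm{Rev}=\mathbb E\sum_{j\in W}b_j .$$

For $j=(i,x)$, let $T_j$ be the $(k-x+1)$-th highest bid of the other bidders. Slot $j$ wins if $b_j>T_j$ and loses if $b_j<T_j$. Define
$$G_j(a)=\Pr[T_j\le a],\qquad \pi_j=\Pr[j\in W\mid m_i,b_i],$$
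$$u_j=(m_j-b_j)\pi_j,\qquad \tilde b_j=\min(b_j,m_j).$$

**Lemma 4.** *The following hold almost surely.*

*(a) For every bidder $i$ and all $z_1\ge\dots\ge z_k\ge0$,*
$$\sum_x u_{ix}\ge\sum_x(m_{ix}-z_x)G_{ix}(z_x).$$

*(b) Every slot has $u_j=(m_j-\tilde b_j)G_j(\tilde b_j)$.*

*(c) Every winning slot has $b_j\le m_j$. A slot with $b_j<m_j$ has $\pi_j=G_j(b_j)$, and it loses only if $T_j>b_j$.*

*Proof.* If bidder $i$ bids $(z_x+\varepsilon)_x$, her slot $x$ wins with probability between $G_{ix}(z_x)$ and $G_{ix}(z_x+\varepsilon)$. Letting $\varepsilon\downarrow0$ proves (a).

Every slot satisfies $u_j\le(m_j-\tilde b_j)G_j(\tilde b_j)$. Part (a) with $z=\tilde b_i$ forces equality in each term, which proves (b). Hence $\pi_j=0$ if $b_j>m_j$, and $\pi_j=G_j(b_j)$ if $b_j<m_j$. Since winning implies $T_j\le b_j$, part (c) follows. ∎

## 3. Proof of Theorem 1

Let $D_i(a)$ be the number of bids of bidder $i$ strictly above $a$. Put
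$$R(a)=\frac1k\,\mathbb E\Big(k-\sum_iD_i(a)\Big)^+ .$$
This is the distribution function of a uniformly random winning bid. So for every bounded measurable $h\ge0$,
$$\mathbb E\sum_{j\in W}\int_0^{b_j}h(a)\,da=k\int_0^\infty h(a)\,(1-R(a))\,da. \tag{1}$$
In particular, $\mathrm{Rev}=k\int_0^\infty(1-R)$, which is finite by Lemma 4(c). We use the convention $0\ln0=0$.

### 3.1 Downward deviations

**Lemma 5.** *Let $X_1,\dots,X_n\ge0$ be independent and take finitely many values. Put*
$$f=\Big(1-\sum_lX_l\Big)^+,\qquad f_i=\Big(1-\sum_{l\ne i}X_l\Big)^+,\qquad R=\mathbb Ef.$$
*Then $\sum_i\mathbb E(f_i-f)\ge -R\ln R$.*

*Proof.* Let $\operatorname{Ent}(f)=\mathbb E[f\ln f]-R\ln R$. Define $\operatorname{Ent}_i(f)$ in the same way, using the expectation $\mathbb E_i$ over $X_i$ alone. Subadditivity of entropy for independent variables [13, Chapter 4] states that
$$\operatorname{Ent}(f)\le\sum_i\mathbb E\operatorname{Ent}_i(f).$$
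For any $y>0$ that does not depend on $X_i$,
$$\operatorname{Ent}_i(f)\le\mathbb E_i[f\ln(f/y)-f+y].$$
Indeed, the right side minus the left is $t\ln(t/y)-t+y\ge0$, where $t=\mathbb E_if$.

Take $y=f_i$. If $f_i=0$, then $f=0$ and the term vanishes. We get
$$\mathbb E[f\ln f]-R\ln R\le\mathbb E\Big[f\sum_i\ln\frac f{f_i}\Big]+\sum_i\mathbb E(f_i-f).$$
When $f>0$ we have $f_i=f+X_i$, and so
$$\prod_i\frac{f_i}f\ge1+\frac{\sum_iX_i}f=\frac1f.$$
The first term on the right is therefore at most $\mathbb E[f\ln f]$. Cancelling it proves the lemma. ∎

**Lemma 6.** *For every $a\ge0$,*
$$\mathbb E\sum_{j\in W:\ b_j>a}\frac{m_j-b_j}{m_j-a}\ \ge\ -k\,R(a)\ln R(a).$$

*Proof.* Fix a bidder $i$ and a realization $(m_i,b_i)$. Her slots with $\tilde b_{ix}>a$ form a prefix $1,\dots,J$. For $y\le J$, replace entries $y,\dots,J$ of $\tilde b_i$ by $a$. The resulting vector is nonincreasing, so Lemma 4(a,b) gives
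$$\sum_{x=y}^J\big[u_{ix}-(m_{ix}-a)G_{ix}(a)\big]\ge0 .$$
The weights $1/(m_{ix}-a)$ are positive and nondecreasing for $x\le J$. They are therefore a nonnegative combination of the indicators of these suffixes. Hence
$$\sum_{x\le J}\frac{u_{ix}}{m_{ix}-a}\ge\sum_{x\le J}G_{ix}(a)=\sum_{x\le D_i(a)}G_{ix}(a). \tag{2}$$
For the equality, note that a slot with $J<x\le D_i(a)$ has $m_{ix}\le a<b_{ix}$. Thus $G_{ix}(a)\le\pi_{ix}=0$.

Let $S_i=(k-\sum_{l\ne i}D_l(a))^+$. Then $G_{ix}(a)=\Pr[S_i\ge x]$. By independence, the right side of (2) has expectation $\mathbb E\min(D_i(a),S_i)$. With $X_l=D_l(a)/k$, this equals $k\,\mathbb E(f_i-f)$. Sum over $i$ and apply Lemma 5. ∎

### 3.2 Upward deviations

Let
$$p_1=\min\{a\ge0:R(a)\ge\tfrac14\},\qquad p_2=\min\{a\ge0:R(a)\ge\tfrac35\},\qquad \Delta=p_2-p_1 .$$
Define three step functions:

| | $0\le a<p_1$ | $p_1\le a<p_2$ | $a\ge p_2$ |
|---|---|---|---|
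| $c(a)$ | $1$ | $0.39$ | $0$ |
| $\alpha(a)$ | $0$ | $1.15$ | $2.5$ |
| $\nu(a)$ | $0$ | $1.5$ | $5.5$ |

The function $\alpha$ will weight the upward deviations and $\nu$ the downward ones. Put
$$\chi(b)=\int_0^\infty c+\int_0^b\alpha=p_1+0.39\Delta+\int_0^b\alpha .$$
For $m>p_1$ and $0\le t\le4/3$, define $z_t(m)\in[p_1,m)$ by
$$\int_{p_1}^{z_t(m)}\frac{\alpha(a)}{m-a}\,da=t .$$
This is possible because the integral diverges at $m$. For $m\le p_1$, set $z_t(m)=0$. Each $z_t$ is nondecreasing in $m$. Write $\hat z=z_{4/3}$.

We will use the tangent inequality
$$\ln(1+y)\le\psi(t)+ty,\qquad \psi(t)=t-1-\ln t\qquad(y\ge0,\ t>0), \tag{3}$$
together with the values
$$\psi(0.47)<0.2251,\quad\psi(0.71)<0.0525,\quad\psi(\tfrac7{30})<0.6887,\quad\psi(\tfrac{53}{80})<0.0743 .$$

**Lemma 7.** *For all $m\ge0$, $\chi(\hat z(m))\ge m$.*

*Proof.* This is clear if $m\le\chi(0)$. Otherwise $m=\chi(z)$ for some $z>p_1$. It suffices to show that $I=\int_{p_1}^z\frac{\alpha(a)}{m-a}\,da\le\frac43$, since then $\hat z(m)\ge z$.

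If $z=p_1+y$ with $0<y\le\Delta$, then $m-z=0.39\Delta+0.15y\ge0.54y$. So
$$I=1.15\ln\Big(1+\frac y{m-z}\Big)<1.15\ln3<\frac43 .$$
If $z=p_2+y$ with $y>0$, then $m-z=0.54\Delta+1.5y$. Applying (3) with $t=0.47$ and $t=0.71$ gives
$$\begin{aligned}I&=1.15\ln\Big(1+\frac{\Delta+y}{m-z}\Big)+1.35\ln\Big(1+\frac y{m-z}\Big)\\&\le1.15\,\psi(0.47)+1.35\,\psi(0.71)+\frac{0.5405\Delta+1.499y}{0.54\Delta+1.5y}\\&<0.33+1.001<\frac43 .\qquad∎\end{aligned}$$

Define
$$A(m,b)=\int_b^{\max(b,\hat z(m))}\frac{\alpha(a)}{m-a}\,da .$$

**Lemma 8.** $\displaystyle \mathrm{OPT}\le\mathbb E\sum_{j\in W}\big[\chi(b_j)+(m_j-b_j)A(m_j,b_j)\big].$

*Proof.* Fix an outcome. Let $O$ be a set of $k$ slots of maximum total value in which each bidder's slots form a prefix.

We first match $O\setminus W$ to $W\setminus O$. List $W\setminus O$ as $j'_1,j'_2,\dots$ in order of nondecreasing bid. List $O\setminus W$ as $j_1,j_2,\dots$, with each bidder's slots in increasing order. We claim that $T_{j_l}\le b_{j'_l}$.

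Suppose that $j_l=(i,x)$ and that bidder $i$ wins $y$ units. Then $x-y\le l$. All her winning slots lie in $O$, so $j'_1,\dots,j'_l$ belong to other bidders. The other bidders win $k-y$ slots, and every bid strictly above $b_{j'_l}$ wins. Hence at most $k-y-l\le k-x$ of their bids exceed $b_{j'_l}$. This proves the claim.

The quantity $\max(b_j,T_j)$ equals $b_j$ for winners and $T_j$ for losers. The matching therefore gives
$$\sum_{j\in O}m_j\le\sum_{j\in W}\chi(b_j)+\sum_{j}\big(m_j-\chi(\max(b_j,T_j))\big)^+ . \tag{4}$$
By Lemma 7, the term for slot $j=(i,x)$ in the last sum is at most
$$\int_{b_j}^{\max(b_j,\hat z(m_j))}\alpha(a)\,\mathbf 1[T_j\le a]\,da.$$
Taking its expectation given $(m_i,b_i)$ replaces the indicator by $G_j(a)$.

Now apply Lemma 4(a,b) to the nonincreasing vector $\big(\max(\tilde b_{ix},z_t(m_{ix}))\big)_x$. Since $z_t(m)\le m$, it differs from $\tilde b_i$ exactly where $z_t(m_{ix})>b_{ix}$. Thus
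$$\sum_{x:\ z_t(m_{ix})>b_{ix}}\Big[\big(m_{ix}-z_t(m_{ix})\big)\,G_{ix}\big(z_t(m_{ix})\big)-u_{ix}\Big]\le0 .$$
Integrate over $t\in[0,4/3]$. In each term substitute $a=z_t(m_{ix})$, so that $dt=\alpha(a)\,da/(m_{ix}-a)$. This gives
$$\sum_x\int_{b_{ix}}^{\max(b_{ix},\hat z(m_{ix}))}\alpha(a)G_{ix}(a)\,da\le\sum_xu_{ix}\,A(m_{ix},b_{ix}).$$
Sum over bidders and take expectations in (4). ∎

### 3.3 Combining the deviations

**Lemma 9.** *Let $0\le b\le m$ and $\sigma=m-b$. Then*
$$\sigma A(m,b)+\int_0^b\frac{\sigma\,\nu(a)}{m-a}\,da\ \le\ \frac43\sigma+\int_0^b(\nu-\alpha).$$

*Proof.* Since $\nu\ge\alpha$, we may assume $\sigma>0$.

If $b<\hat z(m)$, the definition of $\hat z$ shows that the left side equals
$$\frac43\sigma+\int_0^b(\nu(a)-\alpha(a))\,\frac{\sigma}{m-a}\,da.$$
The claim follows from $\sigma\le m-a$.

If $b\ge\hat z(m)$, then $A(m,b)=0$ and the left side equals
$$1.5\,\sigma\ln\Big(1+\frac{(b-p_1)^+}\sigma\Big)+4\,\sigma\ln\Big(1+\frac{(b-p_2)^+}\sigma\Big).$$
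By (3), this is at most
$$\big[1.5\,\psi(\tfrac7{30})+4\,\psi(\tfrac{53}{80})\big]\sigma+0.35\,(b-p_1)^++2.65\,(b-p_2)^+ .$$
The bracket is less than $1.331$, and the last two terms sum to $\int_0^b(\nu-\alpha)$. ∎

*Proof of Theorem 1.* Integrating Lemma 6 against $\nu(a)\,da$ gives
$$0\le\mathbb E\sum_{j\in W}\int_0^{b_j}\frac{(m_j-b_j)\,\nu(a)}{m_j-a}\,da+k\int_0^\infty\nu\,R\ln R .$$
The last integral is finite because $-R\ln R\le1-R$. Add this inequality to Lemma 8, then apply Lemma 9 and (1). The terms involving $\alpha$ cancel, leaving
$$\mathrm{OPT}\le\frac43\,\mathrm{Util}+k\int_0^\infty\big[c+\nu B(R)\big],\qquad B(R)=1-R+R\ln R. \tag{5}$$

We check that $c+\nu B(R)\le\frac43(1-R)$ at every $a$. The function $B$ is convex, with $B(\frac14)<0.404$, $B(\frac35)<0.094$ and $B(1)=0$. So it suffices to check the endpoints of each range of $R$.

- For $a<p_1$ we have $R<\frac14$, and so $1\le\frac43(1-R)$.
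- For $p_1\le a<p_2$ we have $R\in[\frac14,\frac35]$. At the endpoints, $0.39+1.5\cdot0.404<1$ and $0.39+1.5\cdot0.094<\frac8{15}$.
- For $a\ge p_2$ we have $R\in[\frac35,1]$. At the left endpoint, $5.5\cdot0.094<\frac8{15}$. At the right endpoint both sides vanish.

Hence (5) gives $\mathrm{OPT}\le\frac43(\mathrm{Util}+\mathrm{Rev})=\frac43\,\mathrm{SW}$. ∎

## 4. Proof of Theorem 2

Assume that $m_{ix}=0$ for $x>d$. Bidders may still bid on all $k$ slots. Put $s=d/k$. By Theorem 1 we may assume $s\le1/60$.

### 4.1 A maximal inequality

**Lemma 10.** *Let $Y_i(z)\in[0,d]$ be independent random functions on a real interval, either all nondecreasing or all nonincreasing. Put $Y=\sum_iY_i$ and $Z=\sup_z\,(Y(z)-2\,\mathbb EY(z))$. Then $\mathbb E\,e^{Z/d}\le23$.*

*Proof.* For $l=0,1,\dots$, let $I_l=\{z:\ ld\le\mathbb EY(z)<(l+1)d\}$. If $I_l$ is nonempty, monotonicity shows that $Y^{(l)}=\sup_{I_l}Y$ equals $\sum_i\sup_{I_l}Y_i$ and has mean at most $(l+1)d$.

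Independence and the bound $e^y\le1+(e-1)y$ on $[0,1]$ give $\mathbb E\,e^{Y^{(l)}/d}\le e^{(e-1)(l+1)}$. Therefore
$$\mathbb E\,e^{Z/d}\le\sum_{l\ge0}e^{(e-1)(l+1)-2l}=\frac{e^{e-1}}{1-e^{e-3}}<23.\qquad∎$$

### 4.2 Regret against a common price

Let $P$ be the $(k-d+1)$-th highest of all bids, and let $Q$ be its distribution function. Every slot of positive value has index $x\le d$. For such a slot $T_j\le P$, and hence $G_j\ge Q$. Define
$$U(\theta)=\max_{0\le z\le\theta}(\theta-z)Q(z).$$
The maximum is attained by upper semicontinuity. Let $\beta(\theta)$ be the largest maximizer, and put
$$\tau(\theta)=Q(\beta(\theta)),\qquad q_j=Q(\tilde b_j).$$
Raising $\theta$ weakly increases the advantage of a higher bid over a lower one, so $\beta$ is nondecreasing. Allowing all $z\ge0$ does not change the maximum. So $U$ is convex and Lipschitz, with $U'=\tau$ almost everywhere.

At a *level* $\theta\ge0$, call slot $j$ *high* if $m_j>\theta$ and *low* otherwise. Define
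$$r_\theta=\mathbb E\sum_{j\text{ high}}(\tau(\theta)-q_j)^++\mathbb E\sum_{j\text{ low}}(q_j-\tau(\theta))^+,$$
$$\eta_\theta=\mathbb E\sum_{j:\ b_j\le\theta<m_j}(\pi_j-q_j).$$
The quantity $r_\theta$ measures how far the bids are from best responses to $Q$. The quantity $\eta_\theta$ measures the error made by replacing each $G_j$ with $Q$. Its terms are nonnegative by Lemma 4(c).

**Lemma 11.** *We have $\int_0^\infty r_\theta\,d\theta\le\int_0^\infty\eta_\theta\,d\theta<\infty$, and $\eta_\theta\le2d$ for every $\theta$.*

*Proof.* For a slot $j$, the function $F(\theta)=U(\theta)-(\theta-\tilde b_j)q_j$ is convex and nonnegative on $[0,\infty)$. Its derivative is $\tau-q_j$ almost everywhere. Hence
$$\int_0^{m_j}(\tau-q_j)^++\int_{m_j}^\infty(q_j-\tau)^+=F(m_j)-\inf F\le U(m_j)-(m_j-\tilde b_j)q_j .$$
Lemma 4(a) with $z_x=\beta(m_{ix})$ gives $\sum_xU(m_{ix})\le\sum_xu_{ix}$. Summing over all slots,
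$$\int_0^\infty r_\theta\,d\theta\le\mathbb E\sum_{j:\ b_j<m_j}(m_j-b_j)(\pi_j-q_j)=\int_0^\infty\eta_\theta\,d\theta\le\mathrm{Util}.$$

For the second claim, let $P^{(i)}$ be the value of $P$ after $(m_i,b_i)$ is replaced by an independent copy. Given the original $(m_i,b_i)$, it has distribution $Q$. So each slot $j$ of bidder $i$ with $b_j<m_j$ satisfies
$$\pi_j-q_j\le\Pr\big[j\in W,\ b_j<P^{(i)}\ \big|\ m_i,b_i\big].$$
Suppose that $b_j<P^{(i)}$. Then the resampled profile has at least $k-d+1$ winning bids strictly above $b_j$. That profile also has the equilibrium distribution, so these slots have positive value by Lemma 4(c). At most $d$ of them belong to the copy of bidder $i$.

The original profile therefore has at least $k-2d+1$ bids strictly above $b_j$. In any outcome, at most $2d-1$ winning slots have this property. Summing over slots gives $\eta_\theta\le2d$. ∎

### 4.3 The loss at one level

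Let $N_\theta$ be the number of high slots. Put $\mu_\theta=\mathbb EN_\theta$ and $o_\theta=\mathbb E\min(k,N_\theta)$. Define
$$\ell_\theta=\min(k,N_\theta)-\#\{\text{high winners}\}=\min\big(\#\{\text{low winners}\},\ \#\{\text{high losers}\}\big).$$
Then
$$\mathrm{OPT}=\int_0^\infty o_\theta\,d\theta,\qquad \mathrm{OPT}-\mathrm{SW}=\int_0^\infty\mathbb E\ell_\theta\,d\theta. \tag{6}$$
Fix $\theta$ and omit it from the notation. We prove two bounds on $\mathbb E\ell$. The first will be used when there are many high slots, and the second when there are few.

**Lemma 12.** $\mathbb E\ell\le2r+5d$.

*Proof.* Let $M(z)$ count the high slots with $\tilde b_j<z$. For $z>0$, let $L(z)$ count the low slots with $\tilde b_j\ge z$. Both count only slots of positive value, so each bidder contributes at most $d$. Write $\bar M(z)$ and $\bar L(z)$ for their means at fixed $z$.

Suppose first that $P\le\beta$. A high loser has $b_j\le P\le\theta<m_j$. By Lemma 4(c), it satisfies $b_j<T_j\le P$. Thus $\ell\le M(P)$.

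Suppose instead that $P>\beta$. Fewer than $d$ winners bid below $P$, and every winner has $\tilde b_j=b_j$. Thus $\ell\le L(P)+d$.

Let $Z=\max\{0,\ \sup(M-2\bar M),\ \sup(L-2\bar L)\}$. Lemma 10 gives $\mathbb E\,e^{Z/d}\le47$. By Jensen's inequality, $\mathbb EZ\le d\ln47<4d$. In every outcome,
$$\ell\le2\bar M(P)\,\mathbf 1[P\le\beta]+2\bar L(P)\,\mathbf 1[P>\beta]+Z+d .$$
The functions $\bar M$ and $\bar L$ are deterministic, and $P$ has distribution $Q$. Fubini's theorem gives
$$\mathbb E\big[\bar M(P)\mathbf 1[P\le\beta]\big]=\mathbb E\sum_{j\text{ high}}(\tau-q_j)^+,$$
$$\mathbb E\big[\bar L(P)\mathbf 1[P>\beta]\big]=\mathbb E\sum_{j\text{ low}}(q_j-\tau)^+ .$$
These two quantities sum to $r$. ∎

**Lemma 13.** *If $\mu\le2k/3$, then $\mathbb E\ell\le r-\eta+7s\mu$.*

*Proof.* Let $H=\{j:b_j\le\theta<m_j\}$. If $\ell>0$, some low slot wins, and its bid is at most $\theta$. Then every high loser lies in $H$. So $\mathbb E\ell\le\mathbb E\sum_{j\in H}(1-\pi_j)$.

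A slot in $H$ contributes to $r-\eta$ the amount
$$(\tau-q_j)^+-(\pi_j-q_j)=(1-\pi_j)-(1-\tau)+(q_j-\tau)^+ .$$
Any other high slot contributes $(\tau-q_j)^+\ge0\ge-(1-\tau)+(q_j-\tau)^+$. A low slot contributes $(q_j-\tau)^+$. Summing,
$$r-\eta\ge\mathbb E\ell-(1-\tau)\mu+\mathbb E\sum_j(q_j-\tau)^+. \tag{7}$$
If $\tau\ge1-7s$, we are done.

Otherwise let $z=\min\{y:Q(y)\ge1-7s\}$. Then $z>\beta\ge0$ and $\Pr[P\ge z]\ge7s$. Let $K$ count the slots with $\tilde b_j\ge z$. It is a sum of independent variables in $[0,d]$, so $\operatorname{Var}K\le d\,\mathbb EK$. Also $K>k-d$ whenever $P\ge z$.

If $\mathbb EK\le2k/3$, Chebyshev's inequality and $s\le1/60$ would give
$$7s\le\Pr[K>k-d]\le\frac{2dk/3}{(k/3-d)^2}\le\frac23\Big(\frac{60}{19}\Big)^2s<7s,$$
a contradiction. Hence $\mathbb EK>2k/3\ge\mu$.

Each slot counted by $K$ has $q_j\ge1-7s$. So the last term of (7) is at least $(1-7s-\tau)\mu$, and the lemma follows. ∎

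*Proof of Theorem 2.* Let $\mu'=\min(\mu,2k/3)$. We first show that
$$o\ge\tfrac{79}{80}\,\mu'. \tag{8}$$
We may assume $\mu>0$. The variable $N'=(\mu'/\mu)N\le N$ has mean $\mu'$ and variance at most $d\mu'$. For $t>0$ we have $(y-t)^+\le y^2/(4t)$. Taking $y=N'-\mu'$ and $t=k-\mu'\ge k/3$ gives
$$\mathbb E(N'-k)^+\le\frac{3d\mu'}{4k}\le\frac{\mu'}{80}.$$
Since $o\ge\mu'-\mathbb E(N'-k)^+$, this proves (8).

If $\mu>2k/3$, Lemma 12 and the bound $\eta\le2d$ give
$$\mathbb E\ell\le2(r-\eta)+9d=2(r-\eta)+13.5\,s\mu'.$$
If $\mu\le2k/3$, Lemma 13 gives
$$\mathbb E\ell\le2\,\mathbb E\ell\le2(r-\eta)+14\,s\mu'.$$
By (8), at every level we therefore have
$$\mathbb E\ell_\theta\le2(r_\theta-\eta_\theta)+15\,s\,o_\theta .$$
Integrate over $\theta$. By Lemma 11, the first term on the right has nonpositive integral. By (6), $\mathrm{OPT}-\mathrm{SW}\le15\,s\,\mathrm{OPT}$. ∎

## 5. Tightness and comparison with uniform pricing

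*Proof of Theorem 3.* Let $k=\rho d$. There are $\rho$ *strong* bidders and one *weak* bidder, and each is independently active or inactive.

An inactive bidder has zero values and bids zero. An active bidder values each of her first $d$ units at $1$ if she is strong and at $\frac12$ if she is weak. Her other marginal values are zero. She bids one random price in $(0,\frac13)$ on her first $d$ slots and zero on the rest.

For $0\le b\le\frac13$, put $y(b)=\frac{1/3-b}{1/2-b}$. Specify the unconditional price distributions by
$$\Pr[\text{a strong price}>b]=y(b)^{1/\rho},\qquad \Pr[\text{the weak price}>b]=y(b)^{1/\rho}\,\frac{1/2-b}{1-b}.$$
Both functions are continuous and decrease to zero. Their values at $b=0$ are the probabilities of being active.

For each of a bidder's first $d$ slots, $T_j$ is the lowest price among the other $\rho$ bidders. So for $0\le b\le\frac13$,
$$\text{strong:}\quad(1-b)G_j(b)=(1-b)\Big(1-\frac{1/3-b}{1-b}\Big)=\frac23,$$
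$$\text{weak:}\quad\big(\tfrac12-b\big)G_j(b)=\big(\tfrac12-b\big)(1-y(b))=\frac16 .$$
Ties at positive prices have probability zero. A zero bid earns at most these amounts, and a bid above $\frac13$ earns less. Slots of value zero cannot earn positive utility. So every slot's bid is optimal, and the profile is an equilibrium under any tie-breaking rule.

If all bidders are active and a strong bidder has the lowest price, the welfare loss is $d/2$. The lowest strong price exceeds $b$ with probability $y(b)$, which decreases from $\frac23$ to $0$. The weak price exceeds $b$ with probability at least $y(b)/4$. So this event has probability at least
$$\int_0^{2/3}\frac y4\,dy=\frac1{18}.$$
The expected loss is at least $d/36$, while $\mathrm{OPT}\le k$. ∎

Taking $d=1$ and $k=\lceil1/s\rceil$ gives the lower bound $s/72$ stated in the introduction.

**Uniform pricing has no analogue of Theorem 2.** The following example is of the familiar demand-reduction type [1, 12]. Let $k$ be even, and charge the highest losing bid for every unit. Take $k/2$ bidders with marginal values $(2,2,0,\dots)$ and $k/2$ bidders with marginal values $(1,0,\dots)$. Each bids her true value on her first unit and zero on the rest.

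Everyone wins one unit at price zero. A bidder of the first kind who takes more units raises the price to at least $1$. She then earns at most $4-2=2$, which is her current utility. The other bidders already earn their full value. This is therefore a pure equilibrium, with welfare $3k/2$ against an optimum of $2k$.

Uniform pricing does become efficient in large markets with enough noise in supply or demand [10, 14]. Theorem 2 shows that pay-as-bid needs no such noise. On this same instance, every pay-as-bid equilibrium achieves at least a $1-30/k$ fraction of the optimum.
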